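# Symplectic cones beyond $b^+=1$, and a counterexample to the duality conjecture for the surface cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Liu determined the symplectic cone of a 4-manifold with $b^+=1$ and conjectured that it is dual to the cone of symplectic surfaces. We extend their theorem to Kähler surfaces with arbitrary $b^+$: a class is symplectic if its $(1,1)$ part has positive square and it is orthogonal to no exceptional class. A version holds on every minimal symplectic 4-manifold. We also disprove the duality conjecture.

## §1. Introduction

Let $M$ be a closed, connected, oriented smooth 4-manifold. Its symplectic cone $\mathcal C_M\subset H^2(M;\mathbf R)$ consists of the classes of symplectic forms inducing the orientation. The forms with canonical class $K$ give a subset $\mathcal C_{M,K}$. Write $\mathcal E$ for the set of classes of smoothly embedded spheres of square $-1$, and put $\mathcal E_K=\{E\in\mathcal E\mid K\cdot E=-1\}$. We call $M$ minimal if $\mathcal E$ is empty.

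When $b^+=1$ and $\mathcal C_M\neq\emptyset$, Li and Liu [LL, Theorems 2–4] proved that
$$\mathcal C_M=\{e\mid e^2>0,\ e\cdot E\ne0\text{ for all }E\in\mathcal E\}.\tag{1.1}$$
For minimal $M$, they showed that $\mathcal C_{M,K}$ is a whole component of $\{e^2>0\}$, the forward cone $\mathcal{FP}(K)$. They inflate along surfaces supplied by Seiberg–Witten wall crossing, and these surfaces are not available when $b^+>1$. We use closed positive currents instead.

Our first result has no hypothesis on $b^+$. Fix an orthogonal splitting $H^2(M;\mathbf R)=H^+\oplus H^-$ into a positive and a negative definite subspace, each with the norm $|a|=|a^2|^{1/2}$.

**Theorem 1.** *Let $(M,\omega)$ be a minimal symplectic 4-manifold with canonical class $K$. There is a 1-Lipschitz map $\psi:H^-\to H^+$ with $|\psi(v)|=|v|$ and the following property. For every $t>0$ and every $a$ in the convex cone generated by the graph of $\psi$, the class $t[\omega]+a$ lies in $\mathcal C_{M,K}$.*

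Thus the symplectic cone reaches the null cone over every negative direction. If $b^+=1$ and $b^->0$, the graph of $\psi$ must be the boundary of the forward cone, and we recover $\mathcal C_{M,K}=\mathcal{FP}(K)$.

On a Kähler surface we can say which classes are reached.

**Theorem 2.** *Let $X$ be a compact Kähler surface and $e\in H^2(X;\mathbf R)$. If $(e^{1,1})^2>0$ and $e\cdot E\ne0$ for all $E\in\mathcal E$, then $e\in\mathcal C_X$. In particular, for every value of $b^+$,*
$$\mathcal C_X\cap H^{1,1}=\{e\in H^{1,1}(X;\mathbf R)\mid e^2>0,\ e\cdot E\neq0\text{ for all }E\in\mathcal E\}.$$

Li and Usher [LU] studied the problem of representing non-Kähler $(1,1)$ classes by symplectic forms, and solved it for certain configurations of negative curves. Theorem 2 places no condition on those curves.

**Corollary 1.** *Let $(X,\omega)$ be a compact Kähler surface which is neither rational nor ruled. Every finite disjoint union of standard closed balls, of total volume less than that of $X$, embeds symplectically in $X$.*

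For $b^+=1$ this follows from [LL] and the method of Biran [Bi]. For tori and K3 surfaces it is due to Latschev–McDuff–Schlenk [LMS] and Entov–Verbitsky [EV]. The corollary also covers, for example, all products of curves of higher genus and all compact ball quotients.

For a minimal Kähler surface with $b^+>1$ and non-torsion $K$, Taubes' inequalities give $\mathcal C_X\subset\{e^2>0,\ e\cdot K\ne0\}$. Li [L, Question 4.9] asked whether equality holds. Hamilton [H, Conjecture 2] conjectured that $\mathcal C_X$ is at least dense in this set.

**Theorem 3.** *Let $X$ be a compact Kähler surface with $b^+>1$.*

1. *If $X$ has Kodaira dimension one and elliptic fiber class $F$, then*
$$\mathcal C_X=\{e\mid e^2>0,\ e\cdot F\neq0,\ e\cdot E\ne0\text{ for all }E\in\mathcal E\}.$$
2. *Let $X$ be a smooth complete intersection of general type in projective space. Suppose that $e^2>0$, that $e\cdot K\neq0$, and that the projection of $e$ to $K^\perp$ is not a real multiple of a rational class. Then $e\in\mathcal C_X$. In particular Hamilton's conjecture holds for $X$.*

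Dorfmeister and Li [DL] proved part 1 when the minimal model has positive Euler number, and they survey the earlier results on torus bundles. Our proof also covers Euler number zero, with arbitrary multiple fibers and blow ups. Part 2 leaves out only countably many planes. We do not settle Li's question in full for surfaces of general type.

Our last result returns to $b^+=1$. Let $A_K$ be the set of integral classes represented by an embedded $\omega$-symplectic surface for every $\omega$ with canonical class $K$. Let $\mathcal S_K^{\mathbf Q}$ be the rational convex cone it generates. For minimal $M$, Theorem 5 of [LL] gives
$$\mathcal{FP}^{\mathbf Q}(K)\subset\mathcal S^{\mathbf Q}_K\subset\overline{\mathcal{FP}}^{\mathbf Q}(K).\tag{1.2}$$
The Duality Conjecture of [LL] says that $\mathcal S_K^{\mathbf Q}$ and the rational $K$-symplectic cone are dual to each other. For minimal $M$, this means that every nonzero rational class in the closed forward cone belongs to $\mathcal S_K^{\mathbf Q}$. It is false.

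**Theorem 4.** *There is a minimal symplectic 4-manifold with $b_1=0$, $b^+=1$ and $b^-=2$, carrying an integral class $F$ with*
$$K^2=7,\qquad K\cdot F=4,\qquad F^2=0,$$
*on which every $v\in\mathcal S^{\mathbf Q}_K$ of square zero satisfies $(K-F)\cdot v\ge0$. Hence $\mathcal S_K^{\mathbf Q}$ misses all rational rays in an open arc of the boundary of the forward cone, including the ray of $8K-7F$.*

In §2 we decompose a closed positive current into negative curves and a part of non-negative square. This builds on estimates from OpenAI's proof of Donaldson's tamed-to-compatible conjecture [O]. We prove the versions we need. Theorems 1 and 2 and Corollary 1 are proved in §3, and Theorem 3 in §4. The counterexample is in §5, which is independent of §§2–4.

**Conventions.** Homology and cohomology are identified by Poincaré duality. Surfaces may be disconnected. An irreducible $J$-curve is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. In estimates, $c$ and $C$ are positive constants independent of the small scale $\epsilon$.

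## §2. Closed positive currents on almost complex 4-manifolds

### §2.1. Densities and taming forms

Let $J$ be an almost complex structure on $M$. Fix a Hermitian metric with fundamental form $\varphi$. Let $Z\to M$ be the bundle of complex tangent lines, regarded as unit bivectors $\xi=u\wedge Ju$.

A *positive current* is a functional on 2-forms
$$T(\alpha)=\int_Z\alpha(\xi)\,d\mu_T(\xi),$$
where $\mu_T$ is a finite positive measure. Let $m_T$ be the projection of $\mu_T$ to $M$. The current is *closed* if it vanishes on exact forms. It then has a class in $H_2(M;\mathbf R)$, also written $T$.

The following is Sullivan's duality [Su].

**Lemma 2.1.** *A class $e$ contains a symplectic form taming $J$ if and only if $e\cdot T>0$ for every nonzero closed positive current $T$.*

*Proof.* Necessity is clear. Conversely, let $\alpha$ be a closed form in the class $e$. The positive currents of mass one form a weakly compact convex set. The minimax theorem gives
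$$\sup_{\beta\in\Omega^1}\min_T T(\alpha+d\beta)=\min_T\sup_{\beta\in\Omega^1} T(\alpha+d\beta).$$
The inner supremum on the right is $e\cdot T$ if $T$ is closed, and $+\infty$ otherwise. So the right side is positive, and some $\alpha+d\beta$ is positive on every complex line. ∎

Let $T$ be closed and positive. For a vector field $Y$ we have $(L_Y\varphi)(\xi)=\operatorname{div}_\xi Y$, because $(\nabla_Y\varphi)(u,Ju)=0$. Since $T(d\,\iota_Y\varphi)=0$,
$$\Big|\int\operatorname{div}_\xi Y\,d\mu_T\Big|=\Big|\int d\varphi(Y\wedge\xi)\,d\mu_T\Big|\le C\int|Y^\perp|\,d\mu_T,\tag{2.1}$$
where $Y^\perp$ is the component normal to $\xi$.

Thus $\mu_T$ defines a varifold with bounded mean curvature, and the monotonicity formula applies ([A, §5], [Si, §§17, 40]). It shows that $m_T(B_r(x))\le Cr^2$ and that the density
$$\nu_T(x)=\lim_{r\to0}\frac{m_T(B_r(x))}{\pi r^2}$$
exists at every point. With $\rho=d(x,\cdot)$, it also bounds $\int|\nabla^\perp\rho|^2\rho^{-2}d\mu_T$ over a ball of fixed small radius, uniformly in $x$. Therefore
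$$r^{-2}\int_{B_r(x)}|\nabla^\perp\rho|^2\,d\mu_T\longrightarrow0\qquad(r\to0)\tag{2.2}$$
for every $x$, and the left side is uniformly bounded.

### §2.2. Intersection numbers

Below, $\xi$ and $\eta$ are complex lines at nearby points $x$ and $y$. Let $\tau$ be Levi-Civita parallel transport from $y$ to $x$, and put $\sigma=\exp_x^{-1}y$. The next inequality is a version of the angular estimate of [O]. We use a Thom form in place of the Hodge resolvent used there.

**Lemma 2.2.** *For closed positive currents $S,T$ and small $\epsilon$,*
$$S\cdot T\ge c\,\epsilon^{-4}\iint_{d(x,y)<\epsilon}|\xi-\tau\eta|^2\,d\mu_S(\xi)\,d\mu_T(\eta)-C\epsilon^{-2}\int m_T(B_{2\epsilon}(x))\,dm_S(x).$$

*Proof.* Take the Mathai–Quillen Thom form of $TM$ [MQ]. Pull it back by the radial diffeomorphism $v\mapsto v/\sqrt{4-|v|^2}$ and extend by zero. The result is a Thom form
$$\Phi=p(|v|)\,Dv^1\wedge Dv^2\wedge Dv^3\wedge Dv^4+\Phi'$$
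supported in $|v|\le2$. Here $p>0$ on $[0,2)$, the $Dv^i$ are covariant differentials in an oriented orthonormal frame, and each term of $\Phi'$ contains at most two of them.

Let $\Phi_\epsilon$ be the pull back of $\Phi$ by $(x,y)\mapsto\sigma/\epsilon$. It is Poincaré dual to the diagonal, so $S\cdot T=(S\times T)(\Phi_\epsilon)$. The Jacobi equation gives $D\sigma=\tau\,dy-dx+O(|\sigma|^2)$. Hence, identifying 4-vectors with numbers,
$$\Phi_\epsilon(\xi\times\eta)=\epsilon^{-4}p(|\sigma|/\epsilon)\;\xi\wedge\tau\eta+O(\epsilon^{-2}).$$
The self-dual and anti-self-dual parts of a unit simple bivector have equal length. This gives
$$\xi\wedge\tau\eta=\tfrac12|\xi-\tau\eta|^2-|\xi^+-\tau\eta^+|^2.$$
The self-dual part of any complex line is dual to $\varphi/2$, so the last term is $O(|\sigma|^2)$. Integration proves the lemma. ∎

Taking $S=T$ and using $m_T(B_r)\le Cr^2$, we obtain
$$\epsilon^{-4}\iint_{d(x,y)<\epsilon}|\xi-\tau\eta|^2\,d\mu_T\,d\mu_T\le C.\tag{2.3}$$

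### §2.3. Separating the curves

It is shown in [O] that the restriction of $T$ to $\{\nu_T>0\}$ is closed. The Cauchy–Schwarz argument used there also applies to arbitrary functions of the density. This will let us pass to integral currents.

**Lemma 2.3.** *If $T$ is closed and positive, then $h(\nu_T)T$ is closed for every bounded Borel function $h$.*

*Proof.* Choose a smooth $\zeta\ge0$ on $[0,\infty)$, supported in $[0,1)$, with $\pi\int\zeta=1$. The smooth functions
$$\theta_\epsilon(x)=\epsilon^{-2}\int\zeta(|\sigma|^2/\epsilon^2)\,dm_T(y)$$
are uniformly bounded and converge pointwise to $\nu_T$. We claim that
$$\int\big|d\theta_\epsilon|_\xi\big|\,d\mu_T(\xi)\longrightarrow0.\tag{2.4}$$

Fix $\xi$ and a unit vector $u\in\xi$. Then
$$d\theta_\epsilon(u)=-2\epsilon^{-4}\int\zeta'\,\langle\sigma,u\rangle\,d\mu_T(\eta).$$
Decompose vectors at $x$ into parts parallel and normal to $\tau\eta$. On $B_\epsilon(x)$ we have
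$$|u^\perp|=|u\wedge(\tau\eta-\xi)|\le|\xi-\tau\eta|,\qquad|\sigma^\perp|\le\epsilon|\nabla^\perp\rho|.$$
These bound $\langle\sigma^\perp,u\rangle=\langle\sigma^\perp,u^\perp\rangle$.

For the parallel part, put $U(y)=\tau^{-1}u$, so that $|\nabla U|\le C\epsilon$ on $B_\epsilon(x)$. The field $Y=\zeta(|\sigma|^2/\epsilon^2)U$ satisfies
$$\operatorname{div}_\eta Y=\zeta\operatorname{div}_\eta U+2\epsilon^{-2}\zeta'\langle\sigma^\parallel,u\rangle .$$
So (2.1) gives
$$\Big|\epsilon^{-4}\int\zeta'\langle\sigma^\parallel,u\rangle\,d\mu_T\Big|\le C\epsilon+C\epsilon^{-2}\int_{B_\epsilon(x)}|\xi-\tau\eta|\,d\mu_T .$$
Combining the two parts,
$$\big|d\theta_\epsilon|_\xi\big|\le C\epsilon+C\epsilon^{-3}\int_{B_\epsilon(x)}(\epsilon+|\nabla^\perp\rho|)\,|\xi-\tau\eta|\,d\mu_T(\eta).$$
By Cauchy–Schwarz and (2.3), the integral in (2.4) is at most
$$C\epsilon+C\Big(\epsilon^{-2}\iint_{d(x,y)<\epsilon}(\epsilon+|\nabla^\perp\rho|)^2\,d\mu_T\,d\mu_T\Big)^{1/2}.$$
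This tends to zero by (2.2) and dominated convergence, which proves (2.4).

For smooth $h$ and any 1-form $\beta$, we now have
$$T(h(\theta_\epsilon)\,d\beta)=-T(h'(\theta_\epsilon)\,d\theta_\epsilon\wedge\beta)\longrightarrow0.$$
So $h(\nu_T)T$ is closed. This property is preserved by bounded pointwise limits of $h$, hence holds for all bounded Borel functions. ∎

We obtain an almost complex form of Siu's decomposition.

**Proposition 2.4.** *Every closed positive current can be written as*
$$T=P+\sum_i\lambda_iC_i,$$
*where the sum is countable and converges in mass, $\lambda_i>0$, the $C_i$ are irreducible $J$-curves of negative square, and $P$ is a closed positive current with $P^2\ge0$.*

*Proof.* Write $\nu=\nu_T$. For $\delta>0$, the positive current $T_\delta=\nu^{-1}1_{\{\nu>\delta\}}T$ is closed by Lemma 2.3. By the differentiation theorem for measures, its density equals one almost everywhere with respect to its own mass.

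Allard's theorem says that a varifold with bounded first variation and almost everywhere positive density is rectifiable, with multiplicity equal to its density ([A, §5.5], [Si, §42]). By (2.1) it applies to $T_\delta$. So $T_\delta$ is an integer rectifiable cycle whose oriented tangent planes are complex lines.

Rivière and Tian [RT] proved that such a cycle is a $J$-holomorphic curve, provided $J$ is locally compatible with a symplectic form. This proviso always holds in dimension four [Le, Theorem 1]. Thus $T_\delta$ is a finite sum of irreducible $J$-curves.

The current $\nu T_\delta$ is also closed. Each of these curves is a connected smooth surface after finitely many points are removed, so the constancy theorem makes $\nu$ almost everywhere constant on it. Letting $\delta\to0$ gives
$$T=R+\sum_j\lambda_jC_j,\qquad R=1_{\{\nu=0\}}T,$$
with distinct irreducible curves $C_j$ and with $R$ closed.

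Let $S$ be any closed positive current. Lemma 2.2 and dominated convergence give
$$R\cdot S\ge-C\int\nu_S\,dm_R .$$
We apply the density comparison theorems [Si, §3]. Each set $\{\nu_S>\delta\}$ has finite two-dimensional Hausdorff measure. The measure $m_R$ vanishes on all such sets, since it is concentrated where its own density is zero. Therefore $R\cdot S\ge0$.

Let $P$ be the sum of $R$ and the terms $\lambda_jC_j$ with $C_j^2\geq0$. Distinct irreducible curves intersect non-negatively, so $P^2\ge0$. ∎

## §3. The symplectic cone

Let $(M,\omega)$ be symplectic with canonical class $K$. Call an $\omega$-tame $J$ *regular* if every irreducible $J$-curve of negative square has its class in $\mathcal E_K$.

A generic $J$ is regular. Indeed, by transversality [MS], every simple curve $C$ of genus $g$ then satisfies $g-1-K\cdot C\ge0$. The adjunction inequality gives $C^2+K\cdot C\ge2g-2$, with equality only if $C$ is embedded. Hence $C^2\ge g-1$, and a curve of negative square is an embedded sphere with $C^2=K\cdot C=-1$.

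### §3.1. Minimal symplectic manifolds

*Proof of Theorem 1.* Choose a regular $J$. Since $M$ is minimal, there are no $J$-curves of negative square.

Let $N$ be the convex cone of classes of closed positive currents. It is closed, because the closed positive currents with $T(\omega)=1$ form a compact set. By Proposition 2.4, $x^2\ge0$ for all $x\in N$.

Put $N^*=\{y\mid y\cdot x\ge0\text{ for all }x\in N\}$. By Lemma 2.1,
$$t[\omega]+y\in\mathcal C_{M,K}\qquad(t>0,\ y\in N^*).\tag{3.1}$$
In particular $y^2\ge0$ for all $y\in N^*$.

Let $r$ be the involution equal to $\pm1$ on $H^\pm$. For the Euclidean product $\langle a,b\rangle=a\cdot rb$, the polar cone of $N$ is $-rN^*$. Given $v\in H^-$, nearest point projection onto $N$ therefore gives
$$2v=x-ry,\qquad x\in N,\quad y\in N^*,\quad x\cdot y=0.$$
In components,
$$x^+=y^+,\qquad x^-+y^-=2v,\qquad|x^+|^2=\langle x^-,y^-\rangle.$$
Since $|x^-|\le|x^+|$ and $|y^-|\le|x^+|$, we must have $x^-=y^-=v$ and $|x^+|=|v|$.

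Define $\psi(v)=x^+$. Then $n(v)=\psi(v)+v$ has square zero and lies in $N\cap N^*$. Consequently
$$(n(v)-n(v'))^2=-2\,n(v)\cdot n(v')\le0,$$
which says that $\psi$ is 1-Lipschitz. Its graph lies in the convex cone $N^*$, so (3.1) finishes the proof. ∎

### §3.2. Kähler surfaces

Let $J_0$ be $\omega$-tame. Let $V$ be the space of classes of closed $J_0$-anti-invariant 2-forms. These forms are self-dual for any Hermitian metric, so $V$ is positive definite. Assume that
$$\dim V=b^+-1.\tag{3.2}$$
This holds whenever $b^+=1$, since $V$ is orthogonal to $[\omega]$ after adding an element of $V$ to $\omega$, which preserves taming. It also holds for every Kähler surface, where $V^\perp=H^{1,1}(X;\mathbf R)$.

Put $W=V^\perp$, which has signature $(1,b^-)$, and write $e_W$ for the projection of $e$ to $W$. Anti-invariant forms vanish on complex lines. Hence the class of every closed $J_0$-positive current lies in $W$, and the cone of classes taming $J_0$ is invariant under translation by $V$. In particular $[\omega]_W^2>0$. Define
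$$\mathcal{FP}(J_0)=\{e\mid e_W^2>0,\ e_W\cdot[\omega]>0\}.$$
The light cone lemma in $W$ gives
$$e\cdot P>0\quad\text{if }e\in\mathcal{FP}(J_0),\ P\in W,\ P^2\ge0,\ P\cdot[\omega]>0.\tag{3.3}$$

**Proposition 3.1.** *Assume (3.2), and let $e\in\mathcal{FP}(J_0)$.*

1. *If $e$ is positive on every irreducible $J_0$-curve of negative square, then $e$ contains a symplectic form taming $J_0$.*
2. *If $e$ is positive on $\mathcal E_K$, then for every regular $J$ sufficiently close to $J_0$, the class $e$ contains a symplectic form taming $J$.*

Part 1 is a criterion of Nakai–Moishezon type. For certain rational and ruled manifolds such criteria were proved in [LZ] and [Z], and one under hypothesis (3.2) is stated in [WWZ, Theorem 5.1]. Our applications use part 2, in which the nearby structure $J$ need not satisfy (3.2).

*Proof.* For part 1, decompose a nonzero closed positive current by Proposition 2.4. If $P\neq0$, then $P\cdot[\omega]>0$, so $e\cdot P>0$ by (3.3). The class $e$ is also positive on every other term. Apply Lemma 2.1.

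Suppose part 2 fails. By Lemma 2.1, there are regular $J_n\to J_0$ and nonzero closed $J_n$-positive currents $T_n$ with $e\cdot T_n\le0$. Decompose $T_n$ by Proposition 2.4. All the negative curves have classes in $\mathcal E_K$, so the remaining part $P_n$ satisfies
$$P_n\neq0,\qquad e\cdot P_n\le0,\qquad P_n^2\ge0.$$
Normalize so that $P_n\cdot[\omega]=1$. Since $\omega$ tames the $J_n$ uniformly, the masses are bounded. A subsequence converges to a closed $J_0$-positive current $P$. Its class lies in $W$ and satisfies $P^2\ge0$, $P\cdot[\omega]=1$ and $e\cdot P\le0$. This contradicts (3.3). ∎

*Proof of Theorem 2.* For $b^+=1$ this is (1.1), so let $b^+>1$. By [LL, Lemmas 3.5 and 4.4],
$$\mathcal E=\{\pm E_1,\dots,\pm E_l\},\qquad\mathcal E_K=\{E_1,\dots,E_l\},$$
where the $E_i$ are the mutually orthogonal classes of the total exceptional divisors over the minimal model.

Let $J_0$ be the complex structure. Replacing $e$ by $-e$ if necessary, assume $e\in\mathcal{FP}(J_0)$. The reflection in $E_i$ is induced by a diffeomorphism. It preserves $\mathcal{FP}(J_0)$, because $E_i$ is a negative vector of $W$. So we may also assume that $e\cdot E_i>0$ for all $i$. Proposition 3.1(2) now gives $e\in\mathcal C_X$.

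The description of $\mathcal C_X\cap H^{1,1}$ follows, since a symplectic class is never orthogonal to a class in $\mathcal E$ [LL, Lemma 4.4]. ∎

*Proof of Corollary 1.* We use the correspondence between packings and blow ups [MP, §2.1], as in [EV]. Let the balls have capacities $c_i$, so that $\sum c_i^2<[\omega]^2$. Blow up $X$ at distinct points, with exceptional curves $D_i$ and complex structure $J_0$. For small $\delta$, a form isotopic to $\omega$ has a symplectic blow up $\omega_\delta$ which tames $J_0$ and lies in the class $[\omega]-\delta\sum D_i$.

The class $e=[\omega]-\sum c_iD_i$ lies in $\mathcal{FP}(J_0)$. Since $X$ is neither rational nor ruled, $\mathcal E_K$ consists of the $D_i$ and the pull backs of the exceptional divisor classes of $X$. So $e$ is positive on $\mathcal E_K$.

Every irreducible curve other than the $D_i$ leaves a fixed small neighborhood of $\bigcup D_i$, as long as the almost complex structure equals $J_0$ there. Hence we can choose a regular $J$ arbitrarily close to $J_0$ and equal to it near the $D_i$. By Proposition 3.1(2), some form in the class $e$ tames $J$.

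The segment from $\omega_\delta$ to this form consists of symplectic forms for which all the $D_i$ are symplectic. Blowing down along the segment gives a path of symplectic forms on $X$ in the class $[\omega]$. The first is isotopic to $\omega$, and the last admits the required packing. Moser's theorem completes the proof. ∎

## §4. Elliptic surfaces and complete intersections

In both parts of Theorem 3 we move the Hodge structure until Theorem 2 applies.

### §4.1. Kodaira dimension one

*Proof of Theorem 3(1).* The conditions are known to be necessary. We recall the reason for $e\cdot F\neq0$. Modulo torsion, the Seiberg–Witten basic classes have the form $aF+\sum\pm E_i$. For some $a\neq0$, both $a$ and $-a$ occur with every choice of signs ([Br], [FM]). By Taubes [T], pairing with a symplectic class attains its maximum over the basic classes at only one of them. This is impossible if $e\cdot F=0$.

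For the converse we use the classical twisting of an elliptic fibration by fiberwise translations. Over a small disc $\Delta$ of regular values, the fibration is $(\Delta\times\mathbf C)/(\mathbf Z+\tau(z)\mathbf Z)$, with coordinates $(z,w)$. There, each holomorphic 2-form on $X$ reads $\Omega=g_\Omega(z)\,dz\wedge dw$. The map $\Omega\mapsto g_\Omega$ is injective.

Given $s\in C_c^\infty(\Delta,\mathbf C)$, change the complex structure over $\Delta$ by declaring $dz$ and $dw+s\,d\bar z$ to span the $(1,0)$-forms. This span is invariant under the lattice translations and generates a differential ideal. So we obtain a complex structure $J_s$ on the same oriented manifold. It is Kähler because $b_1$ is even, and it has the same $p_g=(b^+-1)/2$.

The forms
$$\Omega_s=\Omega+g_\Omega\,s\,dz\wedge d\bar z$$
are closed and of type $(2,0)$ for $J_s$. By dimension they are all of its holomorphic 2-forms. Their classes are
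$$[\Omega_s]=[\Omega]+\Big(\int_\Delta g_\Omega\,s\,dz\wedge d\bar z\Big)F.$$
As $s$ varies, the coefficient of $F$ ranges over all complex linear functionals of $\Omega$. If $e\cdot F\ne0$, we can therefore choose $s$ so that $e\cdot[\Omega_s]=0$ for every $\Omega$. Then $e$ has type $(1,1)$ for $J_s$, and Theorem 2 applies. ∎

### §4.2. Large monodromy

The use of Ratner's theorem in the next proof follows an idea in [EV].

*Proof of Theorem 3(2).* Let $L=K^\perp\subset H^2(X;\mathbf Z)$. Its signature is $(2p_g,b^-)$, and both entries are at least 3. Let $G$ be the identity component of $O(L\otimes\mathbf R)$. By Ebeling and Beauville ([Eb], [Be]), monodromy diffeomorphisms, which fix $K$, induce a subgroup of finite index in $O(L)$. Its intersection $\Gamma$ with $G$ is a lattice in $G$.

Write $e=aK+v$, with $a\ne0$ and $v\in L\otimes\mathbf R$. Let $H$ be the identity component of the stabilizer of $v$ in $G$. It is generated by unipotent one-parameter subgroups, and its fixed subspace is $\mathbf Rv$.

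The only closed connected unimodular subgroups containing $H$ are $H$ and $G$. Indeed, if $v^2\ne0$, then $H$ is a maximal connected subgroup. If $v^2=0$, the only intermediate group is the identity component of the stabilizer of $\mathbf Rv$, which is not unimodular.

Ratner's orbit closure theorem [R] therefore says that either $\Gamma H$ is dense in $G$, or $\Gamma\cap H$ is a lattice in $H$. In the second case Borel density shows that $\mathbf Rv$ is the fixed subspace of $\Gamma\cap H$, hence rational. This was excluded. So $\Gamma v$ is dense in
$$Gv=\{w\ne0\mid w^2=v^2\}.$$

This quadric meets the open set
$$\{w\mid a^2K^2+(w^{1,1})^2>0\}.$$
If $v^2<0$, take $w$ of type $(1,1)$ and use $e^2>0$. If $v^2>0$, take $w^{1,1}=0$. If $v^2=0$, take $w$ small. Hence some diffeomorphism carries $e$ to a class whose $(1,1)$ part has positive square. Since $X$ is minimal, Theorem 2 applies. ∎

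## §5. The surface cone and the failure of duality

We construct a genus 3 fibration over the sphere with six double fibers and one nodal fiber. The double fibers make the base a hyperbolic orbifold. This gives a lower bound for the genus of a surface which, for some classes of square zero, exceeds the genus prescribed by adjunction.

### §5.1. Six free involutions

Let $\Sigma$ be the double of a sphere with four boundary curves $a,b_1,b_2,b_3$. It has genus 3. Write $t_c$ for the positive Dehn twist about $c$, and read indices modulo 3. With suitable numbering, the lantern relation is
$$t_a\,t_{b_1}t_{b_2}t_{b_3}=t_{x_1}t_{x_2}t_{x_3},$$
where $x_i$ separates $b_{i+1},b_{i+2}$ from $a,b_i$ in the four-holed sphere. Orient the curves so that $x_i=b_{i+1}+b_{i+2}$ in homology.

Using this relation to write a Dehn twist as a product of involutions is an idea of Luo [Lu]; see also [BF]. We need the involutions to be free, and we need to control their action on homology.

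**Lemma 5.1.** *The mapping class $t_a$ is a product of six free orientation-preserving involutions of $\Sigma$ with no common nonzero fixed vector in $H_1(\Sigma;\mathbf Q)$.*

*Proof.* Start with translation by $(1/2,0)$ on $\mathbf R^2/\mathbf Z^2$. It preserves the oriented curve $\gamma_3=\{y=0\}$. Take connected sums with two tori at a pair of exchanged points away from $\gamma_3$. We get a free involution of a genus 3 surface, which exchanges oriented meridians $\gamma_1,\gamma_2$ of the new handles. The complement of $\gamma_1\cup\gamma_2\cup\gamma_3$ is connected.

The oriented curves $b_i,-x_i,b_{i+1}$ are disjoint and homologically independent, so their complement is also connected. Hence an orientation-preserving diffeomorphism carries $(\gamma_1,\gamma_2,\gamma_3)$ to this triple. We obtain a free involution $\iota_i$ which exchanges $b_i$ with $-x_i$ and preserves $b_{i+1}$.

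Put $\iota_i'=t_{b_i}\iota_it_{b_i}^{-1}$, another free involution. Then $\iota_i\iota_i'=t_{x_i}t_{b_i}^{-1}$. The $t_{b_i}$ commute with all twists in the lantern relation, so
$$t_a=\iota_1\iota_1'\,\iota_2\iota_2'\,\iota_3\iota_3'.\tag{5.1}$$

Suppose $u$ is fixed by all six involutions. Then $t_{x_i}t_{b_i}^{-1}$ fixes $u$, so $(u\cdot x_i)x_i=(u\cdot b_i)b_i$. This forces $u\cdot b_i=0$ for each $i$. The $b_i$ span a Lagrangian subspace, hence $u=\sum u_ib_i$.

Within this subspace, the fixed space of $\iota_i$ is spanned by $b_i-x_i$ and $b_{i+1}$. It is given by the equation $u_i+u_{i+2}=0$. The three equations together imply $u=0$. ∎

### §5.2. The manifold

By (5.1), there is a Lefschetz fibration with fiber $\Sigma$ over a sphere with six holes, which has a single vanishing cycle $a$ and the six involutions as boundary monodromies. Fill the boundary component with monodromy $\iota$ by
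$$(\Sigma\times D^2)\big/\big((p,z)\sim(\iota p,-z)\big).$$
This piece is smooth, since $\iota$ is free. Call the resulting closed oriented manifold $M$, and let $F$ be the class of a regular fiber.

Let $B$ be the double cover of the sphere branched at the centers of the six holes. It has genus 2. Correspondingly there is an unbranched double cover $\widetilde M\to M$, in which each added piece lifts to $\Sigma\times D^2$. It carries a Lefschetz fibration
$$f:\widetilde M\to B$$
with two singular fibers, each irreducible with one node. The deck transformation $j$ covers the hyperelliptic involution of $B$.

**Proposition 5.2.** *The manifold $M$ is minimal and has a symplectic form for which the regular fibers are symplectic. Moreover,*
$$b_1=0,\quad b^+=1,\quad b^-=2,\quad K^2=7,\quad K\cdot F=4,\quad F^2=0.$$

*Proof.* Choose a $j$-invariant almost complex structure $J$ on $\widetilde M$ which is standard near the two critical points and makes $f$ holomorphic. It is obtained from an invariant fiberwise complex structure and an invariant horizontal distribution.

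The fiber class is nonzero in real homology, since $c_1(J)$ takes the value $-4$ on it. The Thurston–Gompf construction then gives a symplectic form taming $J$ ([Go, Theorem 3.1]; see also [GS, Theorem 10.2.18]). Its average under $j$ still tames $J$, so it descends to a symplectic form on $M$. Regular fibers are symplectic and have square zero. Adjunction gives $K\cdot F=4$.

A $J$-holomorphic sphere in $M$ lifts to $\widetilde M$ and projects to a point of $B$. It is then constant, because the normalization of every fiber has genus at least 2. A non-minimal symplectic 4-manifold contains a symplectic exceptional sphere (see [LL, §3]), and hence a nonconstant holomorphic sphere for every tame almost complex structure. So $M$ is minimal.

The quotient of $\pi_1(M)$ by the normal closure of the fiber group is generated by elements of order at most two. Thus $H^1(M;\mathbf Q)$ injects into the monodromy invariant part of $H^1(\Sigma;\mathbf Q)$. This part is zero by Lemma 5.1, so $b_1=0$.

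Next, $\chi(\widetilde M)=(-2)(-4)+2=10$. Hence $\chi(M)=5$ and $b_2=3$. The number $b^+$ is odd, since $M$ is almost complex and $b_1=0$. It is not 3, since $F\ne0$ and $F^2=0$. Therefore $b^+=1$, $b^-=2$, and $K^2=2\chi+3\sigma=7$. ∎

### §5.3. Classes of square zero

**Lemma 5.3.** *Let $C\subset M$ be a closed connected oriented surface. If $C$ is a sphere, then $C\cdot F=0$. Otherwise $|C\cdot F|\le-\chi(C)$.*

*Proof.* Let $\widetilde C$ be the preimage of $C$ in $\widetilde M$. A general fiber of $f$ maps diffeomorphically to a regular fiber in $M$. So $f:\widetilde C\to B$ has total degree $C\cdot F$.

A map from a sphere to $B$ has degree zero. By Kneser's inequality [Kn], a map of degree $d$ to $B$ from a connected surface $C'$ of positive genus satisfies $|d|\,|\chi(B)|\le|\chi(C')|$. Summing over the components of $\widetilde C$ gives $2|C\cdot F|\le-2\chi(C)$. ∎

*Proof of Theorem 4.* Let $v\in\mathcal S_K^{\mathbf Q}$ be nonzero with $v^2=0$. By (1.2), $v$ and all elements of $A_K$ lie in the closed forward cone. So does $F$. If $v$ is proportional to $F$, then $(K-F)\cdot v>0$. Otherwise the light cone lemma gives $v\cdot F>0$, which we now assume.

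The class $v$ is a positive rational combination of elements of $A_K$, and it spans an extremal ray of the closed forward cone. Hence some $w\in A_K$ equals $qv$ in rational cohomology, with $q>0$.

The class $w+F$ lies in the forward cone. By [LL, Theorem 2], it contains a symplectic form $\omega$ with canonical class $K$. Since $w\in A_K$, there is an embedded $\omega$-symplectic surface $C$ representing $w$.

No component of $C$ is a sphere. Such a component $S$ would have $S\cdot F=0$ by Lemma 5.3, and hence $S^2\le0$ by the light cone lemma. The components of $C$ are disjoint, so we would get
$$\int_S\omega=(w+F)\cdot S=S^2\le0,$$
which is impossible.

Adjunction and Lemma 5.3, summed over the components, now give
$$K\cdot w=w^2+K\cdot w=-\chi(C)\ge F\cdot w.$$
This proves $(K-F)\cdot v\ge0$.

Finally, $(K-F)^2=-1$. So the inequality $(K-F)\cdot v<0$ cuts out a nonempty open arc in the circle of forward null rays. Rational rays are dense in this circle, because it is a conic with the rational point $F$. Explicitly, $v=8K-7F$ satisfies
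$$v^2=448-448=0,\qquad v\cdot F=32,\qquad v\cdot K=28.$$
It is a nonzero class in the closed forward cone, so it is positive on every class in $\mathcal C_{M,K}$. But $(K-F)\cdot v=-4$, so $v\notin\mathcal S_K^{\mathbf Q}$. ∎

**Remark 5.4.** The duality does hold with currents in place of surfaces. Let $b^+=1$ and let $J$ be regular. By Proposition 3.1(1) and [LL, Theorem 3], the classes taming $J$ are exactly the elements of $\mathcal C_{M,K}$. By Lemma 2.1, the closed dual cone of $\mathcal C_{M,K}$ is then the cone of classes of closed $J$-positive currents. In the example above, $8K-7F$ is represented by such a current for every regular $J$.
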